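\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\FP}{\mathfrak P}

\begin{document}

\title{Roth's theorem fails in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a set of squares of positive relative lower density that contains no three-term arithmetic progression. This answers a question of Gyarmati and Ruzsa. We also show that the largest progression-free subset of the first $N$ squares has $(c+o(1))N$ elements for some $c>0$, and that some set of positive lower density contains no Pythagorean pair. More generally, we classify the density regular homogeneous equations in three variables, of every degree, apart from one explicit family of conics. The obstruction comes from the distribution of the prime factors of a typical integer.
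\end{abstract}

\subjclass[2020]{Primary: 11B30; Secondary: 05D10, 11N36, 11N37.}
\keywords{Roth's theorem, squares, density regularity, Pythagorean pairs, normal order.}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
An equation is \emph{density regular} if every subset of $\N=\{1,2,\dots\}$ of positive upper density contains a solution in distinct integers. Roth's theorem \cite{Roth} says that $x+y=2z$ has this property. His theorem remains true inside some sparse sets: Green \cite{Green} proved that every relatively dense set of primes contains a three-term arithmetic progression. The squares contain many such progressions, $1,25,49$ being the first, and so one may ask the same question about them. Let $r_\square(N)$ be the largest size of a subset of $\{1^2,\dots,N^2\}$ with no non-constant three-term progression.

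\begin{problem*}[Gyarmati and Ruzsa \cite{GR}]
Is $r_\square(N)=o(N)$?
\end{problem*}

A positive answer would make $x^2+y^2=2z^2$ density regular. Nothing local stands in the way. The equation has on the order of $N\log N$ solutions in $[N]^3$, and it has solutions in distinct integers in every residue class. Gyarmati and Ruzsa proved that $r_\square(N)\gg N/\sqrt{\log\log N}$. In the other direction, Browning and Prendiville \cite{BP} proved that $c_1x_1^2+\dots+c_sx_s^2=0$ is density regular when $s\geq5$ and the non-zero integers $c_i$ have sum zero. Chow, Lindqvist, and Prendiville \cite{CLP} obtained the corresponding criterion for finite colorings.

In three variables, Frantzikinakis, Klurman, and Moreira \cite{FKM}, building on \cite{FH}, proved that every set of positive \emph{multiplicative} density contains the two legs of a Pythagorean triple, and also a leg and the hypotenuse of one. They observed that the odd numbers refute the first statement for ordinary density. No residue class refutes the second. For Pythagorean triples in two-colorings see \cite{HKM,Leng}, and for level sets of multiplicative functions see \cite{FKM,AM}.

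We show that the problem of Gyarmati and Ruzsa has a negative answer, and that the second statement of \cite{FKM} also fails for ordinary density. Both facts have the same cause. For all conics outside one explicit family, the deletion of a set of integers of small density destroys every solution except the dilates of finitely many.

\subsection{Progressions of squares and Pythagorean pairs}
Our main result is the following.

\begin{theorem}\label{T:Roth}
There is a set $A\subset\N$ of positive lower density such that
$$
x^2+y^2=2z^2,\qquad x,y,z\in A,
$$
holds only when $x=y=z$.Moreover, $r_\square(N)/N$ converges to a positive constant.
\end{theorem}

\begin{remark}
Such a set $A$ can be found inside any given set of positive lower density (Lemma~\ref{L:consequences}). Taking a residue class and completing the square, we see that Roth's theorem fails in the values of every quadratic polynomial with rational coefficients, for example in the triangular numbers.
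\end{remark}

One can even avoid two of the three variables, and do so while keeping nearly all integers without small prime factors. For $w\geq1$ let $\CR_w$ be the set of positive integers with no prime factor $p\leq w$, and let $\delta_w:=\prod_{p\leq w}(1-1/p)$ be its density. Thus $\CR_1=\N$.

\begin{theorem}\label{T:Pairs}
Let $a,b,c\in\N$ and $\varepsilon>0$. For every sufficiently large $w$ there is a set $A\subset\CR_w$ of lower density at least $(1-\varepsilon)\delta_w$ with the following properties.
\begin{enumerate}[(i)]
\item There are no distinct $y,z\in A$ and $x\in\N$ with $ax^2+by^2=cz^2$.
\item If $ab$ is not a square, or if $ac$ is a square, then there are no distinct $x,y\in A$ and $z\in\N$ with $ax^2+by^2=cz^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Both parts apply when $a,b,c$ are squares. So every case of \cite[Theorem~1.2]{FKM} becomes false when multiplicative density is replaced by ordinary density. For $a=b=c=1$ we obtain a relatively dense set of squares in which no two distinct elements have a square sum or a square difference.
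\end{remark}

\subsection{Homogeneous equations in three variables}
Call a non-degenerate quadratic form $F\in\Z[x,y,z]$ \emph{exceptional} if the three binary forms $F(0,y,z)$, $F(x,0,z)$, $F(x,y,0)$ are irreducible over $\Q$ and have the same splitting field. An indefinite diagonal form is never exceptional, because one of its three restrictions is definite and the other two are not.

\begin{theorem}\label{T:Class}
Let $F\in\Z[x,y,z]$ be a non-zero homogeneous polynomial with no exceptional factor vanishing at $(1,1,1)$. Then $F(x,y,z)=0$ is density regular if and only if $F$ has a factor $ax+by+cz$, where $a,b,c$ are non-zero integers and $a+b+c=0$.
\end{theorem}

The sufficiency is the classical linear theorem, and irreducible factors of degree at least three have too few solutions to matter. The content of Theorem~\ref{T:Class} therefore lies in the quadratic factors.

\subsection{Parametric reformulation of the main results}
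A \emph{pattern} is a set $\CS\subset\N^s$ that contains, with each of its elements, all its rational multiples in $\N^s$. The \emph{height} of $x=(x_1,\dots,x_s)\in\N^s$ is
$$
h(x):=\max_i x_i/\gcd(x_1,\dots,x_s).
$$
A non-constant tuple with all its coordinates in $\CR_w$ has height greater than $w$.

\begin{definition}
A pattern $\CS$ is \emph{thin} if for every $\varepsilon>0$ there is $H_0$ such that the following holds. For every $w\geq1$ there is a set $E\subset\N$ of upper density at most $\varepsilon\delta_w$ such that every $x\in\CS\cap(\CR_w\setminus E)^s$ satisfies $h(x)\leq H_0$.
\end{definition}

A finite union of thin patterns is thin. Given binary quadratic forms $Q_1,\dots,Q_s$ with integer coefficients, let $\CS(Q_1,\dots,Q_s)$ be the set of $x\in\N^s$ that are rational multiples of $(Q_1(v),\dots,Q_s(v))$ for some $v\in\Z^2$. The three theorems above are deduced from the next one.

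\begin{theorem}\label{T:Thin}
Let $s\geq2$ and let $Q_1,\dots,Q_s\in\Z[m,n]$ be non-zero, pairwise non-proportional quadratic forms with no non-constant common factor. Suppose that they are not all irreducible with the same splitting field. Then $\CS(Q_1,\dots,Q_s)$ is thin.
\end{theorem}

\subsection{Other results}
For a partition regular homogeneous linear equation, a positive proportion of the solutions in $[N]$ are monochromatic, the proportion depending only on the equation and the number of colors \cite{FGR}. The same holds for diagonal quadratic equations in at least five variables \cite{Pr}. It fails for the Pythagorean equation, which has on the order of $N\log N$ solutions in $[N]^3$.

\begin{theorem}\label{T:Count}
For every $\varepsilon>0$ there is $r\in\N$ such that, for every $N\geq3$, some $r$-coloring of $[N]$ has only $O(N(\log N)^\varepsilon)$ monochromatic Pythagorean triples.
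\end{theorem}

\subsection{Further directions}
We do not decide whether $x^2+y^2=2z^2$ is partition regular, as conjectured in \cite{GR}. Theorem~\ref{T:Roth} shows that this cannot be proved by passing to a color class of positive upper density. We also do not treat the exceptional conics. The following are representative cases.

\begin{problem}\label{Pr:1}
Let $A\subset\N$ have positive upper density.
\begin{enumerate}[(i)]
\item Must there be distinct $x,y\in A$ and $z\in\N$ with $x^2+y^2=2z^2$?
\item Must $A$ contain three distinct integers of the form $k(m^2+n^2)$, $k(m^2+4n^2)$, $k((m+n)^2+n^2)$?
\end{enumerate}
\end{problem}

Our proof needs a saving of $(\log M)^{-\kappa}$ with $\kappa>1$. For $s$ irreducible forms with a common splitting field, the weights of Section~\ref{SS:weights} give
$$
\kappa=\frac12\max_{0<t\leq1}\big(1-t^s+2s(1-t)+s\log t\big).
$$
This is $0.70\ldots$ for $s=2$ and $0.90\ldots$ for $s=3$. On this heuristic evidence we expect both parts of Problem~\ref{Pr:1} to have positive answers.

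\subsection{Notation}
We write $[N]:=\{1,\dots,N\}$. The letter $p$ denotes a prime, and $\nu_p(x)$ is the exponent of $p$ in $x$. For $v\in\Z^d$, $|v|$ is the maximum norm, and $v$ is \emph{primitive} if its coordinates have greatest common divisor $1$. Implied constants may depend on the forms under consideration. Any other dependence is shown by a subscript.

\section{Roadmap to the proofs}

\subsection{The model case}
This subsection is informal and is not used later. The progressions of squares are parametrized by
$$
x=k\,(m^2+2mn-n^2),\qquad y=k\,(m^2-2mn-n^2),\qquad z=k\,(m^2+n^2).
$$
Let $m,n$ be coprime and of size $M$. A prime $p\equiv5\pmod8$ can divide the third form but neither of the others. A prime $p\equiv7\pmod8$ can divide the first two forms but not the third.

A typical integer has about $\frac14\log\log M$ prime factors up to $M$ in each of these classes. If $x,y,z$ are all typical, these prime factors must almost all come from the common factor $k$. Hence the third form is nearly free of primes $5\bmod 8$, and the other two are nearly free of primes $7\bmod8$. Each of these three conditions has probability about $(\log M)^{-1/2}$.

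There are about $N$ solutions in $[N]^3$ for each dyadic value of $M$, and only about $N(\log M)^{-3/2}$ of them are typical. The sum of $(\log M)^{-3/2}$ over dyadic $M$ converges. So few deletions suffice to destroy all typical solutions with $M$ large. The solutions with $M$ bounded are removed by forbidding small prime factors.

The ingredients of this argument have a history. The construction in \cite{GR} already uses the residue classes modulo $8$ of the prime factors of a primitive solution. Restricting to integers with a normal number of prime factors before taking a first moment is an idea of Erd\H os, familiar from the multiplication table problem and from work on close divisors; see \cite{HT}. We understand that Sawin \cite{Sawin} has recently used an argument of this kind for the harmonic mean, and we claim no priority for that case of Theorem~\ref{T:Class}. What we add is a comparison of the coordinates, class by class and at the scale of the height of the solution, which reaches every non-exceptional conic.

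\subsection{Proof plan for Theorem~\ref{T:Thin}}
Fix $w\geq1$. For a set $\CP$ of primes and $P\geq1$ put
$$
\ell(P):=\sum_{w<p\leq P}\frac1p,\qquad
\ell_\CP(P):=\sum_{\substack{w<p\leq P\\ p\in\CP}}\frac1p,\qquad
\Omega_\CP(x;P):=\sum_{\substack{p\leq P\\ p\in\CP}}\nu_p(x).
$$

\begin{definition}\label{D:normal}
Let $\FP$ be a finite family of sets of primes and let $\eta>0$. We say that $x\in\CR_w$ is \emph{$(w,C)$-normal} if
\begin{enumerate}[(a)]
\item $d^2\mid x$ implies $d\leq C$, and
\item $|\Omega_\CP(x;P)-\ell_\CP(P)|\leq\eta\,\ell(P)+C$ for all $\CP\in\FP$ and all $1\leq P\leq x$.
\end{enumerate}
\end{definition}

The proof has two parts. The first says that most integers are normal.

\begin{lemma}\label{L:normal}
Given $\FP$, $\eta$, and $\varepsilon>0$, there is $C\geq1$ such that, for every $w\geq1$, the elements of $\CR_w$ that are not $(w,C)$-normal have upper density at most $\varepsilon\delta_w$.
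\end{lemma}

The second says that normal integers form few solutions of large height.

\begin{proposition}\label{P:count}
Let $\CS=\CS(Q_1,\dots,Q_s)$ be as in Theorem~\ref{T:Thin}. There are $\FP$ and $\eta>0$ with the following property. For $C,w\geq1$ and $H\geq\max(w,2)$, let $T(N)$ be the number of $x\in\CS\cap[N]^s$ with $h(x)>H$ and all coordinates $(w,C)$-normal. Then
$$
\limsup_{N\to\infty}\frac{T(N)}N\ll_C\delta_w(\log H)^{-1/100}.
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:Thin} assuming Lemma~\ref{L:normal} and Proposition~\ref{P:count}]
Take $\FP,\eta$ from the proposition, and take $C$ from the lemma applied with $\varepsilon/2$. Choose $H_0\geq2$ so large that the bound in the proposition is at most $\varepsilon\delta_w/2$ whenever $H\geq\max(w,H_0)$. This choice does not depend on $w$.

Given $w$, put $H:=\max(w,H_0)$. Let $E$ consist of the elements of $\CR_w$ that are not $(w,C)$-normal, together with the largest coordinate of each $x\in\CS$ that has normal coordinates and height greater than $H$. At most $T(N)$ integers of the second kind lie in $[N]$, so $E$ has upper density at most $\varepsilon\delta_w$.

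If $x\in\CS\cap(\CR_w\setminus E)^s$, then $h(x)\leq\max(w,H_0)$. Since $h(x)=1$ or $h(x)>w$, we get $h(x)\leq H_0$.
\end{proof}

We prove Lemma~\ref{L:normal} in Section~\ref{S:background} and Proposition~\ref{P:count} in Section~\ref{S:count}. The results of the introduction are deduced in Section~\ref{S:main}.

\section{Background and preparation}\label{S:background}

\subsection{An upper bound sieve}
We use the following standard form of Brun's sieve. Let $d\in\{1,2\}$, and for each $p$ let $Z_p\subset\F_p^d$ satisfy $|Z_p|\leq Bp^{d-1}$. Then, for $M\geq1$,
\begin{equation}\label{E:Brun}
\#\{v\in\Z^d\colon |v|\leq2M,\ v\bmod p\notin Z_p\text{ for all }p\leq M\}
\ll_B M^d\exp\Big(-\sum_{p\leq M}\frac{|Z_p|}{p^d}\Big).
\end{equation}
This follows from \cite[Fundamental Lemma~6.3]{IK}, applied with level $M^{1/2}$ to the primes $2B<p<M^{1/2}$. The remainder for a squarefree modulus $q\leq M^{1/2}$ is $O(B^{\omega(q)}M^{d-1})$, where $\omega(q)$ is the number of prime factors of $q$, and the omitted primes change the exponent by $O_B(1)$.

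Let $G_1,\dots,G_r\in\Z[m,n]$ be pairwise non-proportional irreducible forms of degree $1$ or $2$, each with coprime coefficients. Let $\rho_j(p)$ be the number of zeros of $G_j$ on the projective line over $\F_p$. For every non-principal Dirichlet character $\chi$ we have $\sum_{p\leq y}\chi(p)/p=O_\chi(1)$. Together with Mertens' theorem this gives
\begin{equation}\label{E:Mertens}
\sum_{p\leq y}\frac{\rho_j(p)}p=\log\log(3y)+O(1)\qquad(y\geq1).
\end{equation}

The next lemma is a simple case of well known bounds for multiplicative functions; see \cite{HT,BB}. We give a proof because we need uniformity in the functions.

\begin{lemma}\label{L:sieve}
Let $f_0,\dots,f_r\colon\N\to[0,1]$ be completely multiplicative and let $K,M\geq1$. Then
\begin{align}
\sum_{k\leq K}f_0(k)&\ll K\exp\Big(\sum_{p\leq K}\frac{f_0(p)-1}p\Big),\label{E:sieve1}\\
\sum_{\substack{|v|\leq2M\\ G_1(v)\cdots G_r(v)\neq0}}\ \prod_{j=1}^rf_j(|G_j(v)|)&\ll M^2\exp\Big(\sum_{j=1}^r\sum_{p\leq M}\frac{\rho_j(p)(f_j(p)-1)}p\Big),\label{E:sieve2}
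\end{align}
with implied constants independent of $f_0,\dots,f_r$.
\end{lemma}

\begin{proof}
Let $\xi_{j,p}\in\{0,1\}$ be independent random variables, with $\xi_{j,p}=0$ having probability $f_j(p)$. Let $Z_p$ be the union of the zero sets in $\F_p^2$ of those $G_j$ for which $\xi_{j,p}=1$. The probability that a given $v$ is counted in \eqref{E:Brun} is
$$
\prod_{j=1}^r\ \prod_{p\leq M,\ p\mid G_j(v)}f_j(p)\geq\prod_{j=1}^rf_j(|G_j(v)|).
$$
We have $|Z_p|\ll p$. For large $p$ the zero sets of different $G_j$ meet only at the origin, so
$$
\frac{|Z_p|}{p^2}=\sum_{j=1}^r\frac{\xi_{j,p}\rho_j(p)}p+O(p^{-2}).
$$
Now take expectations in \eqref{E:Brun}. By independence, \eqref{E:sieve2} follows from
$$
\mathbb E\,e^{-\xi_{j,p}\rho_j(p)/p}=1-(1-f_j(p))(1-e^{-\rho_j(p)/p})
\leq\exp\Big(\frac{\rho_j(p)(f_j(p)-1)}p+O(p^{-2})\Big).
$$
The same argument with $d=1$ and $Z_p\subset\{0\}$ proves \eqref{E:sieve1}.
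\end{proof}

\subsection{Most integers are normal}
Lemma~\ref{L:normal} is a version of the Hardy--Ramanujan theorem that holds at all scales at once. We use Tur\'an's second moment argument.

\begin{proof}[Proof of Lemma~\ref{L:normal}]
Let $N$ be large in terms of $w$. The number of $x\in\CR_w\cap[N]$ divisible by $d$ is $\delta_wN/d+O_w(1)$ if $d\in\CR_w$, and is zero otherwise. Hence at most $\delta_wN/C_0+O_w(\sqrt N)$ of these $x$ are divisible by $d^2$ for some $d>C_0$. Take $C_0:=\lceil2/\varepsilon\rceil$ and discard them.

Let $\omega_\CP(x;P)$ count the distinct primes $p\leq P$ in $\CP$ that divide $x$. For the remaining $x$ it differs from $\Omega_\CP(x;P)$ by at most $2\log_2C_0$, so it suffices to treat $\omega_\CP$. For $1\leq P\leq N$ we have
\begin{equation}\label{E:Turan}
\sum_{x\in\CR_w\cap[N]}|\omega_\CP(x;P)-\ell_\CP(P)|^2\ll\delta_wN(\ell(P)+1),
\end{equation}
with an absolute constant. Indeed, for $P\leq N^{1/4}$, expanding the square gives at most $\delta_wN\ell_\CP(P)+O_w(P^2)$. The primes in $(N^{1/4},N]$ change $\omega_\CP$ and $\ell_\CP$ by $O(1)$.

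For $j\geq0$ let $P_j$ be the smaller of $N$ and the least $P\geq1$ with $\ell(P)\geq j^2$. Then $\ell(P_j)\leq j^2+1$ and $\ell(P_{j+1})-\ell(P_j)\leq2j+2$. By \eqref{E:Turan}, the inequalities
\begin{equation}\label{E:grid}
|\omega_\CP(x;P_j)-\ell_\CP(P_j)|\leq j^{7/4}+D\qquad(j\geq0,\ \CP\in\FP)
\end{equation}
hold for all $x\in\CR_w\cap[N]$ with at most
$$
O\Big(\delta_wN\,|\FP|\sum_{j\geq0}\frac{j^2+2}{(j^{7/4}+D)^2}\Big)
$$
exceptions. The series tends to zero as $D\to\infty$. Choose $D$, independently of $w$, so that there are at most $\varepsilon\delta_wN/2$ exceptions.

Suppose that $x$ satisfies \eqref{E:grid}, and let $1\leq P\leq x$. Choose $j$ with $P_j\leq P\leq P_{j+1}$ and $P_j<N$, so that $\ell(P)\geq j^2$. Both $\omega_\CP(x;P)$ and $\ell_\CP(P)$ are non-decreasing in $P$. Therefore
$$
|\omega_\CP(x;P)-\ell_\CP(P)|\leq(j+1)^{7/4}+D+2j+2\leq\eta\,\ell(P)+D+O_\eta(1).
$$
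The lemma follows on taking $C$ large in terms of $C_0$, $D$, and $\eta$.
\end{proof}

\section{Counting normal solutions}\label{S:count}
In this section we prove Proposition~\ref{P:count}.

\subsection{Parametrization}
The forms $Q_i$ have no common zero on the complex projective line. Hence $\max_i|Q_i(v)|\asymp|v|^2$. Moreover, the ideal they generate in $\Z[m,n]$ contains $\Delta m^a$ and $\Delta n^a$ for some $\Delta,a\in\N$. So for primitive $v$ the number $e(v):=\gcd(Q_1(v),\dots,Q_s(v))$ divides $\Delta$. Every $x\in\CS$ can therefore be written as
\begin{equation}\label{E:param}
x_i=\frac{k\,|Q_i(v)|}{e(v)},\qquad k\in\N,\quad v\text{ primitive},\quad h(x)\asymp|v|^2.
\end{equation}
After a unimodular change of variables we may assume that $Q_i(1,0)\neq0$ for all $i$. For fixed $n$, the inequality $|Q_i(m,n)|\leq Y$ then confines $m$ to two intervals of length $O(\sqrt Y)$. Thus
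\begin{equation}\label{E:small}
\#\{|v|\leq2M\colon\min_i|Q_i(v)|\leq Y\}\ll M\sqrt Y\qquad(M,Y\geq1).
\end{equation}

Factor $Q_i=c_i\prod_{j=1}^rG_j^{e_{ij}}$, where $c_i\in\Z$, the $G_j$ are as in Section~\ref{S:background}, and each $G_j$ occurs in some $Q_i$. Since $Q_1$ and $Q_2$ are not proportional, $r\geq2$. Let $p_0\geq2$ exceed all prime factors of $\Delta$, of the $c_i$, and of the non-zero discriminants of the $Q_i$.

\subsection{The choice of weights}\label{SS:weights}
We will give each prime factor $p$ of $x_i$ a weight $t_i(p)>0$. A prime factor of $k$, or of $G_j(v)$, then receives the total weight
$$
g_0(p):=\prod_{i=1}^st_i(p),\qquad\text{respectively}\qquad g_j(p):=\prod_{i=1}^st_i(p)^{e_{ij}}.
$$
The saving obtained at $p$ is measured by
\begin{equation}\label{E:theta}
\theta(p):=g_0(p)-1-\log g_0(p)+\sum_{j=1}^r\rho_j(p)(g_j(p)-1).
\end{equation}

\begin{lemma}\label{L:weights}
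Suppose that the $Q_i$ are as in Theorem~\ref{T:Thin} and have non-zero discriminants. There are a finite partition $\FP$ of the primes $p>p_0$, and weights $t_i(p)>0$ that are constant on each of its cells and equal to $1$ for $p\leq p_0$, such that
\begin{enumerate}[(i)]
\item $1/4\leq g_0(p)\leq1$ for all $p$, and $g_j(p)\leq1$ whenever $\rho_j(p)>0$;
\item uniformly in $w,P\geq1$,
$$
\sum_{w<p\leq P}\frac{\theta(p)}p\leq-1.02\,\ell(P)+O(1).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We consider two cases.

\smallskip
{\bf Case 1.} Suppose that two of the forms, say $Q_1$ and $Q_2$, are coprime and are not both irreducible with the same splitting field. For $i=1,2$ and $p>p_0$, let $\chi_i(p)$ be the Legendre symbol of the discriminant of $Q_i$. Then $\sum_{G_j\mid Q_i}\rho_j(p)=1+\chi_i(p)$. Put $t_i(p):=1$ for $i\geq3$, and define $t_1,t_2$ by the following table.
$$
\renewcommand{\arraystretch}{1.2}
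\begin{array}{c|cc|c|c}
(\chi_1(p),\chi_2(p))&t_1(p)&t_2(p)&g_0(p)&\theta(p)\\ \hline
(1,1)&1/2&1/2&1/4&\log4-11/4\\
(1,-1)&1/4&4&1&-3/2\\
(-1,1)&4&1/4&1&-3/2\\
(-1,-1)&1&1&1&0
\end{array}
$$
The weight $4$ is attached only to a form with no zero modulo $p$, so (i) holds.

In the first three rows $\theta(p)<-1.36$. If $Q_1$ or $Q_2$ is reducible, the last row does not occur. Otherwise $\chi_1$, $\chi_2$, and $\chi_1\chi_2$ are all non-principal, so the primes of the last row contribute $\ell(P)/4+O(1)$ to $\ell(P)$. Since $\frac34\cdot1.36=1.02$, we obtain (ii).

\smallskip
{\bf Case 2.} Suppose that no such pair exists. An irreducible $Q_i$ would be coprime to each of the other forms, and so all the forms would be irreducible with the same splitting field. This is excluded. Hence each $Q_i$ is a product of two non-proportional linear forms, and any two of the $Q_i$ share exactly one linear factor.

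A family of pairwise intersecting two-element sets with no common element is a triangle. Therefore $s=r=3$ and, up to constants and order,
$$
Q_1=G_2G_3,\qquad Q_2=G_1G_3,\qquad Q_3=G_1G_2,
$$
with $G_1,G_2,G_3$ linear. Put $t_i(p):=2/3$ for all $i$ and all $p>p_0$. Then $g_0(p)=8/27$, $g_j(p)=4/9$, and
$$
\theta(p)=-\frac{19}{27}+3\log\frac32-\frac53<-1.15.
$$
This gives (i) and (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{P:count}}
For $M\in\{1,2,4,\dots\}$ let $T_M$ be the number of pairs $(k,v)$ in \eqref{E:param} with $M\leq|v|<2M$ that give a tuple counted by $T(N)$. Then $T(N)\leq\sum_MT_M$. For such a pair,
\begin{equation}\label{E:ranges}
M\gg\sqrt H\geq\sqrt w,\qquad k\leq K:=B_1N/M^2,
\end{equation}
where $B_1\geq1$ depends only on the forms. We consider only those $M$ that satisfy the first condition and have $K\geq1$. Since $\delta_w\gg1/\log H$, we have
\begin{equation}\label{E:negligible}
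\sum_M NM^{-3/4}\ll NH^{-3/8}\ll N\delta_w(\log H)^{-1/100}.
\end{equation}
So contributions of size $O_C(NM^{-3/4})$ to $T_M$ are acceptable.

\smallskip
{\bf Step 1 (Small values of the forms).}
Suppose that some $Q_i$ has discriminant zero, so that $Q_i=c_iL^2$ with $L$ linear. By \eqref{E:param}, the square of $L(v)/\gcd(L(v),e(v))$ divides $x_i$. Condition (a) of Definition~\ref{D:normal} gives $|L(v)|\leq C\Delta$. Then \eqref{E:small} yields $T_M\ll_C MK\ll N/M$, and the proposition holds for any $\FP$ and $\eta$.

From now on the discriminants are non-zero. Take $\FP$ and $t_i$ from Lemma~\ref{L:weights}, write $t_i(\CP)$ for the value of $t_i$ on the cell $\CP$, and put
$$
B_2:=\sum_{i=1}^s\sum_{\CP\in\FP}|\log t_i(\CP)|,\qquad\eta:=\frac1{100B_2},\qquad P:=\sqrt M.
$$
By \eqref{E:small}, the pairs with $\min_i|Q_i(v)|\leq\Delta P$ contribute $O(M^{5/4}K)=O(NM^{-3/4})$ to $T_M$. Let $T'_M$ count the remaining pairs. For these, $x_i\geq P$ for all $i$.

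\smallskip
{\bf Step 2 (A multiplicative majorant).}
For a pair counted by $T_M'$, set
$$
W(k,v):=\prod_{i=1}^s\prod_{p\leq P}t_i(p)^{\nu_p(x_i)}.
$$
Condition (b) of Definition~\ref{D:normal}, applied to every $x_i$ at the scale $P$, gives
\begin{equation}\label{E:lower}
\log W(k,v)=\sum_{i=1}^s\sum_{\CP\in\FP}\Omega_\CP(x_i;P)\log t_i(\CP)
\geq\sum_{w<p\leq P}\frac{\log g_0(p)}p-\frac{\ell(P)}{100}-B_2C.
\end{equation}

Define completely multiplicative functions $f_0,\dots,f_r$ by
$$
f_0(p):=\begin{cases}0,&p\leq w,\\ g_0(p),&w<p\leq P,\\ 1,&\text{otherwise},\end{cases}
\qquad
f_j(p):=\begin{cases}0,&p_0<p\leq w,\\ g_j(p),&w<p\leq P\text{ and }\rho_j(p)>0,\\ 1,&\text{otherwise}.\end{cases}
$$
They take values in $[0,1]$ by Lemma~\ref{L:weights}(i). For $p>p_0$ we have
$$
\nu_p(x_i)=\nu_p(k)+\sum_{j=1}^re_{ij}\,\nu_p(G_j(v)).
$$
Since all $x_i$ lie in $\CR_w$, no prime $p\leq w$ divides $k$, and no prime $p_0<p\leq w$ divides any $G_j(v)$. Since $v$ is primitive, no prime with $\rho_j(p)=0$ divides $G_j(v)$. Finally, $t_i(p)=1$ for $p\leq p_0$. It follows that
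\begin{equation}\label{E:factor}
W(k,v)=f_0(k)\prod_{j=1}^rf_j(|G_j(v)|).
\end{equation}
Let $\Sigma_0$ and $\Sigma_1$ be the left sides of \eqref{E:sieve1} and \eqref{E:sieve2}. Summing \eqref{E:factor} over the pairs counted by $T'_M$ and using \eqref{E:lower}, we get
\begin{equation}\label{E:Rankin}
T'_M\ll_C\Sigma_0\,\Sigma_1\exp\Big(\frac{\ell(P)}{100}-\sum_{w<p\leq P}\frac{\log g_0(p)}p\Big).
\end{equation}

\smallskip
{\bf Step 3 (Applying the sieve).}
By \eqref{E:ranges}, $\log(2\min(w,M))\gg\log2w$. Thus \eqref{E:sieve2}, \eqref{E:Mertens}, and $r\geq2$ give
$$
\Sigma_1\ll\frac{M^2}{(\log2w)^2}\exp\Big(\sum_{w<p\leq P}\sum_{j=1}^r\frac{\rho_j(p)(g_j(p)-1)}p\Big).
$$
Similarly, \eqref{E:sieve1} gives
$$
\Sigma_0\ll K\delta_w\,\Gamma_M\exp\Big(\sum_{w<p\leq P}\frac{g_0(p)-1}p\Big),
\qquad\text{where}\quad\Gamma_M:=\exp\Big(\sum_{p>K}\frac{1-f_0(p)}p\Big).
$$
Insert these bounds in \eqref{E:Rankin}. The three sums over primes combine to $\sum_{w<p\leq P}\theta(p)/p$, by \eqref{E:theta}. Lemma~\ref{L:weights}(ii) then yields
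$$
T'_M\ll_C N\delta_w\,\Gamma_M\,(\log2w)^{-2}e^{-1.01\ell(P)}.
$$
We have $e^{-\ell(P)}\ll\log2w/\log2M$. This is Mertens' theorem if $P\geq w$, and it is trivial otherwise. Therefore
\begin{equation}\label{E:dyadic}
T'_M\ll_C N\delta_w\,\Gamma_M\,(\log2M)^{-1.01}.
\end{equation}

\smallskip
{\bf Step 4 (Summing over $M$).}
Let $N$ be large in terms of $w$. If $M\leq N^{1/4}$, then $K\geq\max(P,w)$ and so $\Gamma_M=1$. Since $M\gg\sqrt H$ runs over powers of two, these $M$ contribute
$$
\ll_C N\delta_w(\log H)^{-1/100}.
$$
If $M>N^{1/4}$, then the bound $g_0\geq1/4$ gives $\Gamma_M\ll_w(\log N/\log2K)^{3/4}$. The corresponding values of $K\geq1$ form a geometric progression of ratio $4$ with $O(\log N)$ terms, so the sum of $(\log2K)^{-3/4}$ over them is $O((\log N)^{1/4})$. By \eqref{E:dyadic}, these $M$ contribute
$$
\ll_{C,w}N(\log N)^{-1.01+3/4+1/4}=o(N).
$$
Together with \eqref{E:negligible}, this proves Proposition~\ref{P:count}, and hence Theorem~\ref{T:Thin}.\qed

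\section{Proofs of the main results}\label{S:main}

\subsection{Consequences of thinness}
Call a set $A\subset\N$ \emph{$\CS$-free} if every tuple in $\CS\cap A^s$ is constant. Let $r_\CS(N)$ be the largest size of an $\CS$-free subset of $[N]$.

\begin{lemma}\label{L:consequences}
Let $\CS$ be a thin pattern.
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$ and all large $w$ there is an $\CS$-free subset of $\CR_w$ of lower density at least $(1-\varepsilon)\delta_w$.
\item Every set of positive lower density has an $\CS$-free subset of positive lower density.
\item The ratio $r_\CS(N)/N$ converges to a positive limit.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $w\geq H_0$ in the definition of thinness. A non-constant tuple in $\CR_w^s$ has height greater than $w$, so $\CR_w\setminus E$ is $\CS$-free.

For (ii), let $B$ have lower density $\beta>0$, and apply the definition with $w=1$ and $\varepsilon=\beta/2$. Go through $B\setminus E$ in increasing order. Keep an element unless it equals $am/b$ for some $a,b\leq H_0$ and some $m$ already kept. The resulting set is $\CS$-free. Each kept element excludes at most $H_0^2$ later ones, so its lower density is at least $\beta/(2H_0^2+2)$.

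For (iii), let $\varepsilon>0$ and take $H_0$ and $E$ with $w=1$. Let $\CS'$ be the pattern of tuples in $\CS$ of height at most $H_0$. Removing $E$ from an $\CS'$-free set leaves an $\CS$-free set. Hence
\begin{equation}\label{E:sandwich}
r_{\CS'}(N)-(\varepsilon+o(1))N\leq r_\CS(N)\leq r_{\CS'}(N).
\end{equation}
We show that $r_{\CS'}(N)/N$ converges, by an argument from \cite{GWS}. Let $D$ be the set of positive integers with no prime factor greater than $H_0$. The sets $bD$, $b\in\CR_{H_0}$, partition $\N$, and each tuple in $\CS'$ has all its coordinates in one of them. Let $u(y)$ be the largest size of an $\CS'$-free subset of $D\cap[1,y]$. This function increases by jumps of size one, at the points of some set $J\subset D$. Therefore
$$
\frac{r_{\CS'}(N)}N=\frac1N\sum_{b\in\CR_{H_0}}u(N/b)=\sum_{a\in J}\frac{|\CR_{H_0}\cap[1,N/a]|}N\longrightarrow\delta_{H_0}\sum_{a\in J}\frac1a,
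$$
by dominated convergence, since $\sum_{a\in D}1/a<\infty$. By \eqref{E:sandwich}, the upper and lower limits of $r_\CS(N)/N$ differ by at most $\varepsilon$. So the limit exists, and it is positive by (i).
\end{proof}

\subsection{Proof of Theorems~\ref{T:Roth} and \ref{T:Pairs}}\label{SS:conics}
Let $F(x_1,x_2,x_3)$ be a non-degenerate quadratic form with a non-trivial rational zero. The conic $F=0$ is isomorphic over $\Q$ to the projective line, through a map given by three linearly independent integral binary quadratic forms $Q_1,Q_2,Q_3$. The set of positive solutions is then $\CS(Q_1,Q_2,Q_3)$. The zeros of $Q_i$ correspond to the points of the conic on the line $x_i=0$. So $Q_i$ has the same splitting field as the restriction of $F$ to that line.

Take $F=ax^2+by^2-cz^2$. If it has no non-trivial rational zero there is nothing to prove. No point of the conic has two vanishing coordinates, so $Q_1,Q_2,Q_3$ are pairwise coprime. Their splitting fields are
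$$
\Q(\sqrt{bc}),\qquad\Q(\sqrt{ac}),\qquad\Q(\sqrt{-ab}).
$$
The third is imaginary and the first two are real. By Theorem~\ref{T:Thin}, the patterns $\CS(Q_2,Q_3)$ and $\CS(Q_1,Q_2,Q_3)$ are thin. The first two fields are the same quadratic field exactly when $ab$ is a square and $ac$ is not. In all other cases $\CS(Q_1,Q_2)$ is thin as well.

Theorem~\ref{T:Pairs} follows from Lemma~\ref{L:consequences}(i), applied to $\CS(Q_2,Q_3)$ or to its union with $\CS(Q_1,Q_2)$. Theorem~\ref{T:Roth} follows from parts (i) and (iii) of the same lemma, applied to $\CS(Q_1,Q_2,Q_3)$ with $(a,b,c)=(1,1,2)$.\qed

\subsection{Proof of Theorem~\ref{T:Class}}
Suppose that $F$ has a factor $ax+by+cz$ of the stated kind. Then every triple $(u+bd,u-ad,u)$ with $d\neq0$ is a solution with distinct coordinates. By Szemer\'edi's theorem \cite{Sz}, every set of positive upper density contains such a triple.

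Conversely, suppose that there is no such factor. Let $F_0$ be the product of the irreducible factors of $F$ that do not vanish at $(1,1,1)$, and let $q$ be a prime that does not divide $F_0(1,1,1)$. Then $F_0$ has no zeros with $x\equiv y\equiv z\equiv1\pmod q$. Any remaining linear factor is proportional to the difference of two variables, so it has no zeros with distinct coordinates.

We claim that the positive zeros of every other irreducible factor $F_1$ form a thin pattern. If $F_1$ is a degenerate quadratic form, its rational zeros lie on one line through the origin, and the claim is clear. If $F_1$ is a non-degenerate quadratic form, then it is not exceptional, and the claim follows from Theorem~\ref{T:Thin} and the parametrization in Section~\ref{SS:conics}.

If $F_1$ has degree $d\geq3$, then by \cite[Theorem~3]{HB} it has $O_\varepsilon(Y^{2/d+\varepsilon})$ primitive zeros with coordinates at most $Y$. A primitive zero of height $h$ has at most $N/h$ multiples in $[N]^3$. So there are $O(NH^{-1/4})$ zeros in $[N]^3$ of height greater than $H$. Take $H=\max(w,H_0)$ and let $E$ consist of the largest coordinates of the zeros of height greater than $H$. Since $\delta_w\gg1/\log H$, this proves the claim.

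Now apply Lemma~\ref{L:consequences}(ii) to the union of these thin patterns and to the residue class $1\bmod q$. We obtain a set of positive lower density with no solution of $F=0$ in distinct integers.\qed

\subsection{Proof of Theorem~\ref{T:Count}}
Let $\Omega_3(n)$ be the number of prime factors $p\equiv3\pmod4$ of $n$, counted with multiplicity. Put $L:=\log\log N$ and $\eta:=\varepsilon/3$, and give $n\in[N]$ the color
$$
\min\big(\lfloor\Omega_3(n)/(\eta L)\rfloor,\ \lceil4/\eta\rceil\big).
$$
Up to the order of its legs, a Pythagorean triple has the form
$$
(x,y,z)=k\,(m^2-n^2,\ 2mn,\ m^2+n^2)
$$
with $m>n\geq1$ coprime. In particular $\Omega_3(z)=\Omega_3(k)$.

If the triple has the largest color, then $\Omega_3(k)\geq4L$. Each $k$ occurs in $O(N/k)$ triples. Since $4\log\frac32>\frac32$, the number of such triples is
$$
\ll N(3/2)^{-4L}\sum_{k\leq N}\frac{(3/2)^{\Omega_3(k)}}k
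\leq N(3/2)^{-4L}\prod_{p\leq N}\Big(1-\frac3{2p}\Big)^{-1}\ll N.
$$

If the triple is monochromatic in another color, then $\Omega_3(x)-\Omega_3(z)$ and $\Omega_3(y)-\Omega_3(z)$ are both less than $\eta L$. Hence
$$
\Omega_3\big(mn(m-n)(m+n)\big)<2\eta L.
$$
Apply \eqref{E:sieve2} to these four linear forms, with $f_j=3^{-\Omega_3}$. It shows that the number of such $(m,n)$ with $M\leq m<2M$ is $O\big(3^{2\eta L}M^2(\log2M)^{-4/3}\big)$. Each of them admits at most $N/M^2$ values of $k$. Summing over the powers of two $M$ gives $O(3^{2\eta L}N)=O(N(\log N)^\varepsilon)$ triples.\qed

\begin{thebibliography}{99}

\bibitem{AM} G.~Azevedo, J.~Moreira. Pythagorean triples in level sets of completely multiplicative functions. arXiv:2607.04903.

\bibitem{BB} R.~de la Bret\`eche, T.~D.~Browning. Sums of arithmetic functions over values of binary forms. \emph{Acta Arith.} \textbf{125} (2006), 291--304.

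\bibitem{BP} T.~D.~Browning, S.~Prendiville. A transference approach to a Roth-type theorem in the squares. \emph{Int. Math. Res. Not.} (2017), no.~7, 2219--2248.

\bibitem{CLP} S.~Chow, S.~Lindqvist, S.~Prendiville. Rado's criterion over squares and higher powers. \emph{J. Eur. Math. Soc.} \textbf{23} (2021), 1925--1997.

\bibitem{FGR} P.~Frankl, R.~L.~Graham, V.~R\"odl. Quantitative theorems for regular systems of equations. \emph{J. Combin. Theory Ser. A} \textbf{47} (1988), 246--261.

\bibitem{FH} N.~Frantzikinakis, B.~Host. Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 67--157.

\bibitem{FKM} N.~Frantzikinakis, O.~Klurman, J.~Moreira. Partition regularity of Pythagorean pairs. \emph{Forum Math. Pi} \textbf{13} (2025), e5; arXiv:2309.10636.

\bibitem{GWS} R.~L.~Graham, H.~S.~Witsenhausen, J.~H.~Spencer. On extremal density theorems for linear forms. In \emph{Number Theory and Algebra}, Academic Press, 1977, 103--109.

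\bibitem{Green} B.~Green. Roth's theorem in the primes. \emph{Ann. of Math.} \textbf{161} (2005), 1609--1636.

\bibitem{GR} K.~Gyarmati, I.~Z.~Ruzsa. A set of squares without arithmetic progressions. \emph{Acta Arith.} \textbf{155} (2012), 109--115.

\bibitem{HT} R.~R.~Hall, G.~Tenenbaum. \emph{Divisors}. Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{HB} D.~R.~Heath-Brown. The density of rational points on curves and surfaces. \emph{Ann. of Math.} \textbf{155} (2002), 553--595.

\bibitem{HKM} M.~Heule, O.~Kullmann, V.~Marek. Solving and verifying the Boolean Pythagorean triples problem via cube-and-conquer. In \emph{SAT 2016}, Lecture Notes in Comput. Sci. 9710, 228--245.

\bibitem{IK} H.~Iwaniec, E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Leng} J.~Leng. A new proof of two-color partition regularity of Pythagorean triples. arXiv:2609.34676.

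\bibitem{Pr} S.~Prendiville. Counting monochromatic solutions to diagonal Diophantine equations. \emph{Discrete Anal.} (2021); arXiv:2003.10161.

\bibitem{Roth} K.~F.~Roth. On certain sets of integers. \emph{J. London Math. Soc.} \textbf{28} (1953), 104--109.

\bibitem{Sawin} W.~Sawin. Sets of unit fractions without two members whose average is a unit fraction. Preprint, 2026. (Cited from memory; not used in the proofs.)

\bibitem{Sz} E.~Szemer\'edi. On sets of integers containing no $k$ elements in arithmetic progression. \emph{Acta Arith.} \textbf{27} (1975), 199--245.

\end{thebibliography}

\end{document}
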